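\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}

\title{The threshold for phase transition in the two-dimensional\\ long-range random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random field Ising model on $\Z^2$ with a summable ferromagnetic interaction $J$, and we set
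$\kappa=\liminf_{R\to\infty}(\log R)^{-3/4}\sum_xJ(x)\min\{|x|,R\}$.
For a wide class of lattice-symmetric interactions, which contains all radially nonincreasing ones and all those with a finite moment of some positive order, we prove that there is a phase transition if and only if $\kappa>0$. In particular, $J(x)=|x|^{-3}(\log(1+|x|))^{-\omega}$ produces long-range order exactly when $\omega\le1/4$. We also prove that, for every $J$ with $\kappa<\infty$, the magnetization $m$ at disorder strength $\eps$ satisfies either $m=0$ or $\kappa m\ge c\eps$. Hence the transition at the threshold is discontinuous.
\end{abstract}

\section{Introduction}

A weak random field destroys the order of the planar Ising model, and sufficiently long interactions restore it. This paper determines how long they have to be.

Throughout, an \emph{interaction} is a function $J:\Z^2\to[0,\infty)$ with $J(0)=0$, $J(x)=J(-x)$ and $0<\sum_xJ(x)<\infty$. We write $|x|$ for the supremum norm and $\Lambda_N=[-N,N]^2\cap\Z^2$. Given a finite $\Lambda\subset\Z^2$ and a field $f:\Lambda\to\mathbb R$, the Hamiltonian is
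\[
H_{\Lambda,f}(\sigma)=-\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J(x-y)\sigma_x\sigma_y-\sum_{x\in\Lambda}f_x\sigma_x .
\]
Let $\mu^\pm_{\Lambda,f}$ be the Gibbs measure at inverse temperature $\beta\in(0,\infty)$ with all spins outside $\Lambda$ equal to $\pm1$. Let $Z^\pm_{\Lambda,f}$ be its partition function, and put $F^\pm_\Lambda(f)=\beta^{-1}\log Z^\pm_{\Lambda,f}$. The monotone limits as $\Lambda\uparrow\Z^2$ are denoted by $\mu^\pm_f$. We take $f=\eps h$, where $\eps>0$ and the $h_x$ are independent standard Gaussian variables under $\P$, and we study the magnetization
\[
m=m(\beta,\eps)=\E\,\mu^+_{\eps h}(\sigma_0).
\]
By the FKG inequality and ergodicity, the Gibbs measure is almost surely unique if $m=0$, while $\mu^+_{\eps h}\neq\mu^-_{\eps h}$ almost surely if $m>0$. We say that there is a \emph{phase transition} if $m>0$ for some $\beta$ and $\eps$.

For nearest-neighbor interactions, the prediction of Imry and Ma \cite{IM} was confirmed by Bricmont and Kupiainen \cite{BK}, who proved order in dimensions $d\ge3$, and by Aizenman and Wehr \cite{AW}, who proved uniqueness for $d\le2$. Ding and Zhuang \cite{DZ} later found a Peierls argument for $d\geq3$ in which the field is flipped together with the spins. For $J(x)=|x|^{-\alpha}$, order was obtained by Cassandro, Orlandi and Picco \cite{COP} in part of the one-dimensional range, and by Affonso, Bissacot and Maia \cite{ABM} for $d\ge3$. Ding, Huang and Maia \cite{DHM} settled the remaining power laws. In the plane they proved a phase transition for $2<\alpha\le3$, whereas uniqueness holds for $\alpha>3$ by \cite{AW}.

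These results do not locate the two-dimensional threshold. Up to constants, flipping a square of side $R$ costs $RS(R)$, where
\[
S(R)=\sum_{x\in\Z^2}J(x)\min\{|x|,R\}.
\]
The uniqueness theorem of \cite{AW} concerns bounded $S$, and the borderline case $\alpha=3$ of \cite{DHM} has $S(R)\asymp\log R$. We show that the dividing line lies strictly between the two, and that the relevant quantity is
\[
\kappa=\liminf_{R\to\infty}\frac{S(R)}{(\log R)^{3/4}}\in[0,\infty].
\]
We use two assumptions, where $x^\perp=(-x_2,x_1)$.
\begin{itemize}
\item[\textbf{(R)}] $J(x^\perp)=J(x)$ for all $x$.
\item[\textbf{(D)}] There are $C<\infty$ and $\delta\in(0,1]$ such that $\sum_{z\in Z}J(z)\le Cr^{-\delta}$ for every $r\ge1$ and every set $Z\ni0$ whose points are at mutual distance at least $r$.
\end{itemize}
Condition \textbf{(D)} clearly holds if $\sum_x|x|^\delta J(x)<\infty$ for some $\delta>0$. It also holds whenever $J$ is comparable to a nonincreasing function of some norm. Indeed, in that case each $J(z)$ with $z\in Z\setminus\{0\}$ is at most $Cr^{-2}\sum_{|y-z|<r/2}J(y)$.

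\begin{theorem}\label{thm:main}
Assume \textbf{(R)} and \textbf{(D)}. There is a phase transition if and only if $\kappa>0$. More precisely:
\begin{itemize}
\item[(i)] If $\kappa>0$, then for every $c_1>0$ there are $\eps_1,\beta_1>0$ such that, for $\eps<\eps_1$ and $\beta>\beta_1$, we have $\mu^+_{\eps h}(\sigma_0=-1)<c_1$ with $\P$-probability at least $1-c_1$.
\item[(ii)] If $\kappa=0$, the Gibbs measure is almost surely unique for all $\beta$ and all $\eps>0$.
\end{itemize}
\end{theorem}

Part (i) contains \cite[Theorem 1.2]{DHM}, where $\kappa=\infty$. Part (ii) is the case $\kappa=0$ of the next theorem, which needs neither \textbf{(R)} nor \textbf{(D)}.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c_2>0$ such that, for every interaction with $\kappa<\infty$ and all $\beta,\eps\in(0,\infty)$,
\[
\text{either}\quad m(\beta,\eps)=0\qquad\text{or}\qquad\kappa\, m(\beta,\eps)\ge c_2\,\eps .
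\]
\end{theorem}

\begin{corollary}
Let $J$ satisfy \textbf{(R)} and $J(x)\asymp|x|^{-3}(\log(1+|x|))^{-\omega}$. There is a phase transition if and only if $\omega\le1/4$. If $\omega=1/4$, then $\beta\mapsto m(\beta,\eps)$ is discontinuous for every small $\eps$, and $\eps\mapsto m(\beta,\eps)$ is discontinuous on $(0,\infty)$ for every large $\beta$.
\end{corollary}

\begin{proof}
Here $\kappa$ is infinite, positive and finite, or zero according as $\omega<1/4$, $\omega=1/4$ or $\omega>1/4$. Let $\omega=1/4$. Then $m=0$ for small $\beta$ by Dobrushin's criterion, and $m=0$ for $\eps>\kappa/c_2$ by Theorem \ref{thm:gap}. On the other hand $m>0$ for small $\eps$ and large $\beta$. Since $m$ takes no value in $(0,c_2\eps/\kappa)$, it cannot pass continuously between these regimes.
\end{proof}

The exponent $3/4$ comes from the matching theorem of Leighton and Shor \cite{LS}; see also \cite{Ta}. Ding and Wirth \cite{DW} showed that it governs the correlation length of the nearest-neighbor model. Theorem \ref{thm:gap} is a disorder-driven counterpart of the Thouless effect \cite{Th}, which was proved for the pure inverse-square chain in \cite{ACCN}. For pure chains with arbitrary interactions, Wang, Li, Chen and Yao \cite{WLCY} recently obtained an existence criterion and a magnetization gap of the same form as ours, with $\log R$ in place of $(\log R)^{3/4}$. There the competitor of the energy is entropy, and the proofs use percolation.

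We do not know whether \textbf{(D)} can be removed from part (i). It excludes only interactions that decay extremely slowly and also concentrate on sparse sets. Condition \textbf{(R)} cannot simply be dropped. The interaction $|x_1|^{-2}\one_{\{x_2=0\}}$ has $\kappa=\infty$, but it describes independent chains, for which uniqueness holds \cite{AW}.

\subsection{Proof strategy for long-range order}
As in \cite{DZ}, we flip the spins and the field in a set $B$, and we must bound the resulting change of free energy by the interaction $P(B)$ across the boundary of $B$. The works \cite{ABM,DHM} use the coarse-graining of \cite{FFS}, which pays for the length of the boundary once at every dyadic scale. This costs a full logarithm. We instead use Talagrand's comparison theorem to pass to the linear process $\sum_{x\in B}h_x$, and we decompose that process along the scales $\ell_j=2^{2^j}$. Each block of scales is handled by the Leighton--Shor bound if the energy at that scale comes from short bonds, and by averaging along long bonds otherwise.

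Our contours belong to the multiscale family introduced in \cite{FS} and developed in \cite{ABM}; removing isolated pieces level by level also appears in \cite{Ga}. Since $J$ may be irregular, we cannot bound the interaction of a contour with larger ones deterministically. We control it by a downward induction on the scale.

\subsection{Proof strategy for the gap}
Following \cite{AW}, we bound a difference of free energies from both sides. The lower bound adapts the polygon growth of Ding and Wirth \cite{DW}, including their use of monotone increments. It produces a region of diameter $R$ for which the difference is at least of order $\eps mR(\log R)^{3/4}$. With plus and minus boundary conditions, the trivial upper bound $CRS(R)$ would give only $\eps m\le C\kappa$. We replace the boundary conditions by a weak uniform field outside the region. A long bond then joins two spins that are each only partially ordered, and the upper bound improves to $Cm^2RS(R)$.

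\medskip
Section \ref{sec:order} proves Theorem \ref{thm:main}(i). We construct the Peierls map in Section \ref{sec:map}, deduce the theorem from three propositions in Section \ref{sec:proof}, and prove these in Sections \ref{sec:energy}--\ref{sec:field}. Section \ref{sec:gap} proves Theorem \ref{thm:gap} and is independent of Section \ref{sec:order}, apart from the following notation.

For finite $B\subset\Z^2$, let $\partial B$ be the set of nearest-neighbor edges leaving $B$. Edges are identified with their midpoints. Put $h(B)=\sum_{x\in B}h_x$ and
\[
d_B(z)=|B\triangle(B+z)|,\qquad P(B)=\sum_{x\in B,\,y\notin B}J(x-y)=\frac12\sum_zJ(z)d_B(z).
\]
The function $d_B$ is even and subadditive, and $|\partial B|=d_B(e_1)+d_B(e_2)$. In particular $d_B(z)\le|z|\,|\partial B|$.

\section{Phase transition for $\kappa>0$}\label{sec:order}

In this section we assume \textbf{(R)}, \textbf{(D)} and $\kappa>0$. Constants $c,C$ depend only on $J$ and may change from line to line.

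By \textbf{(R)}, the group generated by the support of $J$ is an ideal $w\Z[i]$ of $\Z[i]=\Z^2$. The model splits into independent copies of the model with interaction $x\mapsto J(wx)$, which satisfies the same three assumptions. So we may assume that the support generates $\Z^2$. Subadditivity of $d_B$ then gives $|\partial B|\le CP(B)$. After rescaling $J$, $\eps$ and $\beta$, we may assume
\begin{equation}\label{eq:norm}
|\partial B|\le P(B)\quad\text{for all finite }B .
\end{equation}

\subsection{The construction of the Peierls map}\label{sec:map}

Let $\ell_j=2^{2^j}$ and $r_j=(M\ell_{j+1})^{7/\delta}$ for $j\ge0$, where $M$ is a large integer fixed in Proposition \ref{prop:energy}. The \emph{$r$-components} of a set of edges are its connected components when edges at distance at most $r$ are declared adjacent.

Fix a box $\Lambda$ and a configuration $\sigma$ equal to $+1$ outside $\Lambda$. Let $E_0=\partial\{x:\sigma_x=-1\}$. Recursively, the \emph{contours of level $j$} are the $r_j$-components of $E_j$ with at most $\ell_{j+1}$ edges, and $E_{j+1}$ is what remains of $E_j$ after removing them. The contours partition $E_0$.

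A contour $\gamma$ is a union of $1$-components of $E_0$, so it contains an even number of edges of each plaquette. Hence $\gamma=\partial B_\gamma$ for a unique finite set $B_\gamma$, its \emph{interior}. Since $\Lambda^c$ is connected, $B_\gamma\subset\Lambda$. Moreover,
\begin{equation}\label{eq:product}
\sigma_x=\prod_\gamma(-1)^{\one_{B_\gamma}(x)}.
\end{equation}
By the isoperimetric inequality, $|B_\gamma|\le|\gamma|^2$ and every point of $B_\gamma$ is within distance $|\gamma|$ of $\gamma$.

Choose $b$ such that $k(4Mk^2)^{7/\delta}\le(2k)^b$ for all $k\ge1$.

\begin{definition}
A finite set $B$ is \emph{tight} if, for every $e\in\partial B$ and every integer $1\le k\le|\partial B|$, at least $k$ edges of $\partial B$ lie within distance $(2k)^b$ of $e$. Let $\cB_n$ consist of the empty set and of all tight sets $B\ni0$ with $P(B)\le n$.
\end{definition}

Taking $k=|\partial B|$ shows that $B\cup\partial B$ has diameter at most $(2|\partial B|)^b$ when $B$ is tight.

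\begin{lemma}\label{lem:tight}
If $\gamma$ has level $j$, then $\ell_j<|\gamma|\le\ell_{j+1}$ and $B_\gamma$ is tight.
\end{lemma}

\begin{proof}
For $i<j$, the contour $\gamma$ is a union of $r_i$-components of $E_i$, each with more than $\ell_{i+1}$ edges. Together with $|\gamma|\ge4>\ell_0$, this gives the first claim. Given $e\in\gamma$ and $k\le|\gamma|$, let $i\le j$ be minimal with $k\le\ell_{i+1}$, so that $\ell_{i+1}\le4k^2$. The $r_i$-component of $e$ in $\gamma$ has at least $k$ edges. Hence $k$ of them lie within distance $kr_i\le(2k)^b$ of $e$.
\end{proof}

Let $\tau_B$ change the sign of a configuration or a field on $B$. Our Peierls map is $(h,\sigma)\mapsto(\tau_Bh,\tau_B\sigma)$, where $B$ is the interior of a contour. We call $B\subset\Lambda$ \emph{removable} for $\sigma$ if
\[
H_{\Lambda,0}(\sigma)-H_{\Lambda,0}(\tau_B\sigma)=-2\sum_{x\in B,\,y\notin B}J(x-y)\sigma_x\sigma_y\ \ge\ P(B).
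\]

\subsection{Proof of Theorem \ref{thm:main}(i)}\label{sec:proof}

Let $W_j$ be the union of the interiors of all contours of level at least $j$. For $U\subset\Z^2$, let $P(B;U)$ be the sum of $J(x-y)$ over the pairs $x\in B$, $y\notin B$ with $\{x,y\}\cap U\ne\emptyset$. We first prove the theorem assuming the next three propositions.

\begin{proposition}\label{prop:energy}
If $M$ is large enough, then for every contour $\gamma$ of level $j$, either $B_\gamma$ is removable or $P(B_\gamma;W_{j+1})\ge1/2$.
\end{proposition}

\begin{proposition}\label{prop:count}
For $n\ge2$ we have $|\cB_n|\le e^{Cn}$, and every $B\in\cB_n$ has $|B|\le Cn^2(\log n)^{-3/2}$.
\end{proposition}

\begin{proposition}\label{prop:width}
For $n\ge2$ we have $\E\max_{B\in\cB_n}h(B)\le Cn$.
\end{proposition}

Put $\Delta_B=F^+_\Lambda(\eps\tau_Bh)-F^+_\Lambda(\eps h)$. As observed in \cite[Lemma 3.1]{DZ},
\begin{equation}\label{eq:subg}
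\P(|\Delta_B-\Delta_{B'}|>t)\le2\exp\Big(-\frac{t^2}{8\eps^2|B\triangle B'|}\Big).
\end{equation}
Indeed, given the field outside $B\triangle B'$, the difference is an odd function of the remaining coordinates, with Lipschitz constant at most $2\eps|B\triangle B'|^{1/2}$.

We use Talagrand's comparison theorem in the following form \cite[Theorems 8.5.5 and 8.6.1]{V}. Let $\cB\ni\emptyset$ be a finite family of finite sets, and let $(\Delta_B)_{B\in\cB}$ satisfy \eqref{eq:subg} and $\Delta_\emptyset=0$. Then, for an absolute constant $C$ and every $u>0$, with probability at least $1-2e^{-u^2}$,
\begin{equation}\label{eq:tal}
\max_{B\in\cB}\Delta_B\le C\eps\Big(\E\max_{B\in\cB}h(B)+u\max_{B\in\cB}|B|^{1/2}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\Q$ be the joint law of $h$ and of $\sigma\sim\mu^+_{\Lambda,\eps h}$. If $B$ is removable for $\sigma$, then
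\[
\mu^+_{\Lambda,\eps h}(\sigma)\le e^{-\beta P(B)+\beta\Delta_B}\,\mu^+_{\Lambda,\eps\tau_Bh}(\tau_B\sigma).
\]
Summing over $\sigma$ gives $\mu^+_{\Lambda,\eps h}(B\text{ is removable})\le e^{-\beta P(B)+\beta\Delta_B}$.

Fix $x\in\Z^2$ and $n\ge4$, and apply \eqref{eq:tal} to the translates by $x$ of the sets in $\cB_n$. By Propositions \ref{prop:count} and \ref{prop:width}, for small $\eps$ all these sets have $\Delta_B\le n/4$, except with probability $2\exp(-c\eps^{-2}(\log n)^{3/2})$. Therefore
\[
\Q\big(\text{some tight $B\ni x$ with $n/2<P(B)\le n$ is removable}\big)\le2e^{-c\eps^{-2}(\log n)^{3/2}}+e^{(C-\beta/4)n}.
\]
Given $K\ge1$, the right side is at most $n^{-K}$ for all $n\geq 4$, provided that $\eps$ is small and $\beta$ is large. We sum over the powers of two $n>\ell_j$ and use Lemma \ref{lem:tight} and \eqref{eq:norm}. This yields
\begin{equation}\label{eq:rare}
\Q\big(x\in B_\gamma\text{ for some contour $\gamma$ of level $j$ with $B_\gamma$ removable}\big)\le\ell_j^{-K}.
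\end{equation}

Let $p_j=\sup_x\Q(x\in W_j)$. Suppose that $x\in B_\gamma$, where $\gamma$ has level $j$ and $B_\gamma$ is not removable. By tightness, $B_\gamma\subset x+\Lambda_\rho$ with $\rho=(2\ell_{j+1})^b$. Proposition \ref{prop:energy} then gives
\[
\sum_{u\in x+\Lambda_\rho}\sum_{y\in\Z^2}J(u-y)\big(\one_{W_{j+1}}(u)+\one_{W_{j+1}}(y)\big)\ge\frac12 .
\]
By Markov's inequality, this event has probability at most $C\rho^2p_{j+1}$. Combined with \eqref{eq:rare}, this gives
\[
p_j\le\ell_j^{-K}+\ell_j^{C_0}p_{j+1},
\]
where $C_0$ depends only on $J$.

Take $K\ge C_0+1$. If $p_{j+1}\le2\ell_{j+1}^{-K}=2\ell_j^{-2K}$, it follows that $p_j\le2\ell_j^{-K}$. Since $\Lambda$ is finite, $p_j=0$ for large $j$, and downward induction gives $p_0\le2^{1-K}$. By \eqref{eq:product}, $\Q(\sigma_0=-1)\le2^{1-K}$. Let $\Lambda\uparrow\Z^2$, choose $K$ with $2^{1-K}<c_1^2$, and apply Markov's inequality.
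\end{proof}

\subsection{Energy bounds}\label{sec:energy}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Write $B=B_\gamma$. For $i\le j$, let $U_i$ be the union of the interiors of the contours of level $i$ other than $\gamma$. We claim that
\begin{equation}\label{eq:shield}
P(B;U_i)\le\frac{C}{M\ell_{i+1}}P(B),
\end{equation}
with $C$ independent of $M$. Put $L=\ell_{i+1}$ and $s=(ML)^2$. Each interior making up $U_i$ has at most $L^2$ points. These interiors are at distance at least $r_i-2L\ge r_i/2$ from each other and from $\gamma$. Also $2s+2\le r_i/4$.

Consider the ordered pairs $(y,x)$ with $y\in U_i$ and with exactly one of $x,y$ in $B$.

Suppose first that $x$ is within distance $s+1$ of $\gamma$. There are at most $Cs^2|\gamma|$ such $x$. Split $U_i$ into $L^2$ sets, each containing at most one point of each interior. Each of these sets, together with $x$, has mutual distances at least $r_i/4$. By \textbf{(D)} and \eqref{eq:norm}, these pairs contribute at most $Cs^2L^2r_i^{-\delta}|\gamma|\le CP(B)/(ML)$.

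For every other pair, $\one_B$ is constant on $x+\Lambda_s$ and on $y+\Lambda_s$. So all the translates $(y+u,x+u)$ with $u\in\Lambda_s$ also have exactly one point in $B$. A given pair arises as such a translate at most $L^2$ times, because a translate of $\Lambda_s$ contains at most $L^2$ points of $U_i$. These pairs therefore contribute at most $2L^2s^{-2}P(B)$. This proves \eqref{eq:shield}.

Fix $M$ so large that $\sum_{i\le j}P(B;U_i)\le P(B)/8$. If $x\in B$, $y\notin B$, and neither point lies in $W_{j+1}\cup\bigcup_{i\le j}U_i$, then $\sigma_x\sigma_y=-1$ by \eqref{eq:product}. Hence
\[
H_{\Lambda,0}(\sigma)-H_{\Lambda,0}(\tau_B\sigma)\ge\tfrac32P(B)-4P(B;W_{j+1}).
\]
Since $P(B)\ge4$, the proposition follows.
\end{proof}

We next extract from $\kappa>0$ the information needed at each scale. Choose $c_0>0$ such that $S(\ell_j^{1/4})\ge2c_02^{3j/4}$ for all $j\ge2$. Put
\[
S_j=\sum_{|z|\le\sqrt{\ell_j}}|z|J(z),\qquad T_j=\sum_{|z|>\sqrt{\ell_j}}J(z).
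\]
We call $j\ge2$ \emph{short} if $S_j\ge c_02^{3j/4}$, and \emph{long} otherwise. Since $S(\ell_j^{1/4})\le S_j+\ell_j^{1/4}T_j$, every long $j$ satisfies $T_j\ge c_0\ell_j^{-1/4}$.

The length of the boundary of $B$ at scale $\ell_j$ will be measured by
\[
\lambda_j(B)=\min_{0<|z|\le\sqrt{\ell_j}}\frac{d_B(z)+d_B(z^\perp)}{|z|}.
\]
Let $\varphi_s$ be the law of the difference of two independent uniform points of $\{0,\dots,s-1\}^2$. Then $\varphi_s\le s^{-2}$, and $\|\one_B-\one_B*\varphi_s\|_1\le sP(B)$ by \eqref{eq:norm}.

\begin{lemma}\label{lem:scales}
Let $j\ge2$, $\ell=\ell_j$, and let $B$ be finite.
\begin{itemize}
\item[(a)] For all $y\in\Z^2$, we have $d_B(y)\le2|y|\lambda_j(B)+2\sqrt\ell\,P(B)$.
\item[(b)] We have $\sum_{i\text{ short}}2^{3i/4}\lambda_i(B)\le CP(B)$.
\item[(c)] If $j$ is long and $s\ge\sqrt\ell$ is an integer, there is a symmetric probability measure $\nu$ on $\Z^2$, not depending on $B$, such that
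\[
\|\one_B-\one_B*\nu\|_1\le Cs\ell^{-1/8}P(B),\qquad\|\varphi_s*\nu\|_\infty\le3s^{-2}\ell^{-1/8}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $z$ attain the minimum defining $\lambda_j(B)$. Write $y=pz+qz^\perp+w$ with integers $|p|,|q|\le2|y|/|z|$ and with $|w|\le2|z|$. Now use subadditivity and \eqref{eq:norm}.

(b) The sequence $\lambda_i=\lambda_i(B)$ decreases to zero. Let $i(z)$ be the least $i\ge2$ with $|z|\le\sqrt{\ell_i}$. By \textbf{(R)},
\[
4P(B)=\sum_zJ(z)\big(d_B(z)+d_B(z^\perp)\big)\ge\sum_zJ(z)|z|\lambda_{i(z)}=\sum_{k\ge2}S_k(\lambda_k-\lambda_{k+1}).
\]
Since $S_k$ is nondecreasing, $\sum_{i\le k,\ i\text{ short}}2^{3i/4}\le CS_k$. Multiply by $\lambda_k-\lambda_{k+1}$ and sum over $k$.

(c) Let $k=\lceil s\ell^{-3/8}\rceil$. Let $\nu$ be the law of $pz$, where $p$ is uniform on $\{0,\dots,k-1\}$ and $z$ is independent with law $T_j^{-1}J(z)\one_{\{|z|>\sqrt\ell\}}$. The mean of $d_B(pz)$ is at most $2(k-1)P(B)/T_j$, which gives the first bound. For each $z$, a translate of the support of $\varphi_s$ contains at most $2s/\sqrt\ell+1\le3s/\sqrt\ell$ multiples of $z$. Thus $\varphi_s*\nu\le3s^{-1}\ell^{-1/2}/k$, which gives the second.
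\end{proof}

\begin{lemma}\label{lem:iso}
Every finite nonempty $B$ satisfies $P(B)\ge c|B|^{1/2}(\log|B|)^{3/4}$.
\end{lemma}

\begin{proof}
We may assume that $v=|B|$ is large. Let $R=\lceil\sqrt v\rceil$, and choose $j$ such that $\ell=\ell_j$ satisfies $\ell\le R<\ell^2$.

Suppose that $j$ is short. Since $\sum_y|B\cap(B+y)|=v^2$, some $y\in\Lambda_R$ has $d_B(y)\ge v$. Parts (a) and (b) of Lemma \ref{lem:scales} give $v\le CR(\log R)^{-3/4}P(B)$.

Suppose that $j$ is long, and apply part (c) with $s=\lceil3R\ell^{-1/16}\rceil$. Then $\one_B*\varphi_s*\nu\le1/3$ everywhere, so
\[
2v/3\le\|\one_B-\one_B*\varphi_s*\nu\|_1\le CsP(B)\le CR^{31/32}P(B).\qedhere
\]
\end{proof}

\subsection{Entropy bound}\label{sec:entropy}

\begin{lemma}\label{lem:cont}
For $n\ge2$ and $i\ge0$ there is a family $\mathcal O_{n,i}$ of at most $\exp(Cn\ell_i^{-1/2})$ sets of edges, each of size at most $n\ell_i^C$, such that for every $B\in\cB_n$ some $\Omega\in\mathcal O_{n,i}$ contains $\partial B$.
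\end{lemma}

\begin{proof}
Let $\rho_i=2(2\ell_i)^b$ and let $B\in\cB_n$ be nonempty. If $\ell_i>n$, put $N_i=\{0\}$. Otherwise let $N_i$ be a maximal subset of $\partial B$ with mutual distances greater than $\rho_i$. In the latter case $|N_i|\le n/\ell_i$. Indeed, if $\ell_i\le|\partial B|$, the disjoint balls of radius $\rho_i/2$ around the points of $N_i$ each contain $\ell_i$ edges of $\partial B$; and if $\ell_i>|\partial B|$, then $|N_i|=1$.

In all cases, $\partial B$ is contained in the set $\Omega$ of edges within distance $\rho_i$ of $N_i$, and $|\Omega|\le Cn\rho_i^2$. Given $N_{i+1}$, and for $\ell_i\le n$, the set $N_i$ consists of at most $n/\ell_i$ edges taken from a known set of size at most $Cn\rho_{i+1}^2$. There are at most $\exp(Cn\ell_i^{-1}\log\ell_i)$ such choices. We conclude by multiplying these bounds over all indices $i'\ge i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
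A finite set is determined by its boundary, so Lemma \ref{lem:cont} with $i=0$ gives $|\cB_n|\le e^{Cn}$. The volume bound follows from Lemma \ref{lem:iso}.
\end{proof}

\subsection{Control of the external field}\label{sec:field}

We use two known facts. First, by Gaussian concentration, if $Y_1,\dots,Y_N$ are $L$-Lipschitz functions of $h$, then
\begin{equation}\label{eq:max}
\E\max_iY_i\le\max_i\E Y_i+L\sqrt{2\log N}.
\end{equation}
Second, we need the Leighton--Shor bound, in the form of \cite[Proposition 2.2 and the argument following it]{DW}. If $(\xi_q)$ are independent standard Gaussians indexed by a square of side $\ell\ge2$, then $Y=\max_A|\xi(A)|/|\partial A|$ satisfies
\begin{equation}\label{eq:LS}
\P\big(Y>C(\log\ell)^{3/4}+t\big)\le2e^{-t^2/2}\qquad(t>0).
\end{equation}
The maximum may be taken over all nonempty subsets of the square, since it is attained at a connected one. It follows that every function $v$ on the square with mean zero satisfies
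\begin{equation}\label{eq:dual}
\sum_q\xi_qv_q\le CY\sum_{q\sim q'}|v_q-v_{q'}|,
\end{equation}
where the last sum is over adjacent sites of the square. To see this, extend $v$ by zero and decompose it into level sets. This gives \eqref{eq:dual} with an additional sum of $|v|$ over the sides of the square. That sum is at most $C\ell^{-1}\|v\|_1+C\sum_{q\sim q'}|v_q-v_{q'}|$, and the $\ell^1$ Poincar\'e inequality absorbs the first term.

\begin{proof}[Proof of Proposition \ref{prop:width}]
For $B\in\cB_n$, write $f=\one_B$ and $g_j=f*\varphi_{\ell_j}-f*\varphi_{\ell_{j+1}}$. Since $f*\varphi_s\to0$ in $\ell^2(\Z^2)$ as $s\to\infty$,
\[
h(B)=\langle h,f-f*\varphi_{\ell_2}\rangle+\sum_{j\ge2}\langle h,g_j\rangle .
\]
The first term has variance at most $Cn$. By \eqref{eq:max} and Proposition \ref{prop:count}, its expected maximum over $\cB_n$ is at most $Cn$. Put
\[
G_j(B)=\langle h,g_j\rangle-C_12^{3j/4}\lambda_j(B)\one_{\{j\text{ short}\}},
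\]
where $C_1$ is a large constant. By Lemma \ref{lem:scales}(b), it suffices to prove $\E\max_{\cB_n}G_j\le Cn2^{-j}$.

We have $\|g_j\|_2^2\le\|g_j\|_1\le2\ell_{j+1}n$ and $\log|\mathcal O_{n,j+3}|\le Cn\ell_{j+1}^{-2}$. By \eqref{eq:max}, maximizing over $\Omega\in\mathcal O_{n,j+3}$ therefore costs at most $Cn\ell_{j+1}^{-1/2}$. So we fix such an $\Omega$, write $\ell=\ell_j$, note that $|\Omega|\le n\ell^C$, and prove
\begin{equation}\label{eq:block}
\E\max_{B\in\cB_n,\ \partial B\subset\Omega}G_j(B)\le Cn2^{-j}.
\end{equation}

\emph{Case (i): $j$ is short.} For $u\in\{0,\dots,\ell^2-1\}^2$, partition $\Z^2$ into squares $Q$ of side $\ell^2$ with corners in $u+\ell^2\Z^2$. Divide each $Q$ into squares $q$ of side $\ell$. Let $f_Q$ and $f_q$ be the averages of $f$, and let $g^u$ equal $f_q-f_Q$ on $q\subset Q$. The average of $g^u$ over $u$ is $g_j$, so we may prove \eqref{eq:block} with $g^u$ in place of $g_j$.

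Let $Y_Q$ be the variable of \eqref{eq:LS} built from $\xi_q=h(q)/\ell$ with $q\subset Q$. By \eqref{eq:dual},
\[
\langle h,g^u\rangle\le C\ell\sum_QY_QV_Q,\qquad V_Q=\sum_{q\sim q'\text{ in }Q}|f_q-f_{q'}|.
\]
Here $V_Q\le2\ell^2$, and $V_Q=0$ unless $Q$ contains an edge of $\Omega$. By Lemma \ref{lem:scales}(a),
\[
\ell\sum_QV_Q\le\ell^{-1}\big(d_B(\ell e_1)+d_B(\ell e_2)\big)\le4\lambda_j(B)+4n\ell^{-1/2}.
\]
Take $t$ to be a large multiple of $2^{3j/4}$, so that $\E(Y_Q-t)_+\le C\exp(-(\log\ell)^{3/2})$. Then
\[
\langle h,g^u\rangle\le Ct\lambda_j(B)+Ctn\ell^{-1/2}+C\ell^3\sum_{Q\text{ containing an edge of }\Omega}(Y_Q-t)_+ .
\]
For large $C_1$, the first term is absorbed by the penalty in $G_j$. The other two do not depend on $B$, and their expectation is at most $Cn2^{-j}$.

\emph{Case (ii): $j$ is long.} We have $\varphi_{2s}=\varphi_s*\pi_s$, where $\pi_s$ is a probability measure on $\{-s,0,s\}^2$. Thus $g_j$ is the sum of $\varphi_s*(f-f*\pi_s)$ over the $2^j$ powers of two $s\in[\ell,\ell^2)$.

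Fix such an $s$, put $g=f-f*\pi_s$, and take $\nu$ from Lemma \ref{lem:scales}(c). Let $\Omega'$ be the set of sites within distance $s$ of $\Omega$. Then $|\Omega'|\le n\ell^C$ and
\[
|g|\le\one_{\Omega'},\qquad\|g\|_1\le sn,\qquad\|g-g*\nu\|_1\le Cs\ell^{-1/8}n .
\]
With $Y=h*\varphi_s$ and $Y'=h*\varphi_s*\nu$, we have
\[
\langle h,\varphi_s*g\rangle=\langle Y,g-g*\nu\rangle+\langle Y',g\rangle .
\]
The variances of $Y_x$ and $Y'_x$ are at most $s^{-2}$ and $3s^{-2}\ell^{-1/8}$. Truncating at $t=s^{-1}\log\ell$ and $t'=2s^{-1}\ell^{-1/16}\log\ell$, we obtain
\[
\langle h,\varphi_s*g\rangle\le Cn\ell^{-1/16}\log\ell+\sum_x(|Y_x|-t)_+(\one_{\Omega'}+\one_{\Omega'}*\nu)(x)+\sum_{x\in\Omega'}(|Y'_x|-t')_+ .
\]
The right side does not depend on $B$, and the two sums have expectation at most $C|\Omega'|e^{-(\log\ell)^2/2}$. Summing over $s$ proves \eqref{eq:block}.
\end{proof}

\section{The magnetization gap}\label{sec:gap}

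In this section $J$ is any interaction with $\kappa<\infty$. We fix $\beta$ and $\eps$, and we assume that $m>0$. All comparisons between magnetizations below follow from the FKG inequality.

\subsection{Local estimates}

For an integer $k$ and $\eta>0$, put
\[
\overline u_x=\mu^+_{x+\Lambda_k,\,\eps h+2\eta}(\sigma_x),\qquad\underline u_x=\mu^-_{x+\Lambda_k,\,\eps h-2\eta}(\sigma_x).
\]
We fix $k$ so large that, for all sufficiently small $\eta$,
\begin{equation}\label{eq:105}
\E\overline u_x=-\E\underline u_x\le1.05\,m .
\end{equation}
For a square $Q$, consider the Ising model on $Q$ with interaction $J$, free boundary condition and field $\eps h+v$. Let $\cM_Q(h)$ be the set of its magnetization profiles $(u_x)_{x\in Q}$, as $v$ ranges over all fields with $|v_x|\le2\eta+\sum_{y\notin Q}J(x-y)$. The next lemma is the source of the factor $m^2$.

\begin{lemma}\label{lem:two}
There are $\eta>0$ satisfying \eqref{eq:105} and an integer $N$ such that, if $Q$ is a square of side $N$ and $h'$ is an independent copy of $h$, then
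\[
\E\sup_{u\in\cM_Q(h),\ u'\in\cM_Q(h')}\Big|\sum_{x\in Q}u_xu'_x\Big|\le2m^2N^2 .
\]
\end{lemma}

\begin{proof}
All sums in this proof are over the sites with $x+\Lambda_k\subset Q$; the other sites contribute $O(kN)$. For these sites $\underline u_x\le u_x\le\overline u_x$. Let $a_x=(\overline u_x+\underline u_x)/2$, and define $a'_x$ in the same way from $h'$. These variables are centered, bounded by $1$, and independent at distances greater than $2k$. Write
\[
u_xu'_x=(u_x-a_x)(u'_x-a'_x)-a_xa'_x+a'_xu_x+a_xu'_x .
\]
By \eqref{eq:105} and independence, the first term contributes at most $(1.05m)^2N^2$. The second contributes at most $C_kN$, by a variance bound.

For the third term, let $F(f)$ be $\beta^{-1}$ times the logarithm of the free partition function on $Q$ in the field $f$. Let $\langle\cdot\rangle$ denote the free Gibbs average in the field $\eps h$, and set $a'_x=0$ at the omitted sites. For $t>0$, convexity gives
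\[
\pm\sum_xa'_xu_x\le\frac{F(\eps h+v\pm ta')-F(\eps h+v)}t\le\frac1{\beta t}\log\Big\langle2\cosh\Big(\beta t\sum_xa'_x\sigma_x\Big)\Big\rangle+\frac{2\|v\|_1}t .
\]
Here $\|v\|_1\le2\eta N^2+P(Q)$. For fixed $\sigma$, split the sites into $(2k+1)^2$ classes of independent variables. The inequalities of H\"older and Hoeffding then give $\E\exp(\pm\beta t\sum_xa'_x\sigma_x)\le\exp(C_k\beta^2t^2N^2)$. Averaging first over $h'$ and using Jensen's inequality, we get
\[
\E\sup_u\Big|\sum_xa'_xu_x\Big|\le C_k\beta tN^2+\frac{\beta^{-1}\log2+4\eta N^2+2P(Q)}t .
\]
The fourth term is symmetric. Since $P(Q)=o(N^2)$, we conclude by choosing $t$ small, then $\eta$ small, and then $N$ large.
\end{proof}

We fix these $\eta$ and $N$. For $k'\ge k$, put
\[
D^{\rm loc}_x=\mu^-_{x+\Lambda_{k'},\,\eps h+\eta}(\sigma_x)-\mu^+_{x+\Lambda_{k'},\,\eps h-\eta}(\sigma_x).
\]

\begin{lemma}\label{lem:loc}
If $k'$ is large enough, then $\E D^{\rm loc}_x\ge m$.
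\end{lemma}

\begin{proof}
Let $m^\pm(t)=\E\mu^\pm_{\eps h+t}(\sigma_0)$; both functions are nondecreasing. For large boxes we have $|F^+_\Lambda-F^-_\Lambda|\le2P(\Lambda)=o(|\Lambda|)$. Differentiating in the uniform field and passing to the limit gives $\int_0^\eta m^-=\int_0^\eta m^+$. Thus $m^-(\eta)\ge m^+(0)=m$. By symmetry, $\E D^{\rm loc}_x\to2m^-(\eta)$ as $k'\to\infty$.
\end{proof}

We fix such a $k'$. Let $n$ be large and $R=64^n$. Choose an integer $L$ with $R^2\sum_{|z|>L}J(z)\le1$, and let $\Lambda=\Lambda_{2R+L}$. For $A\subset\Lambda$, define
\[
X(A,h)=F^+_\Lambda(\eps h+\eta\one_{A^c})-F^-_\Lambda(\eps h-\eta\one_{A^c}).
\]
This is an odd function of $h$. Its derivative in $h_x$ is $\eps D^A_x$, where $D^A_x$ is the difference between the magnetizations at $x$ in the two systems. Let $D_x=\mu^+_{\eps h}(\sigma_x)-\mu^-_{\eps h}(\sigma_x)$, so that $\E D_x=2m$. For $A'\subset A$ and $x\in\Lambda$ we have $D_x\le D^A_x\le D^{A'}_x$. If moreover $x+\Lambda_{k'}\subset\Lambda$, then $D^{A'}_x\le\overline u_x-\underline u_x$, and hence
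\begin{equation}\label{eq:D1}
\E\big(D^{A'}_x-D^A_x\big)\le0.1\,m .
\end{equation}
Finally,
\begin{equation}\label{eq:D2}
D^{A'}_x\ge D^{\rm loc}_x\quad\text{if }x+\Lambda_{k'}\subset\Lambda\setminus A'.
\end{equation}

\subsection{The construction of the region and the lower bound}

Let $\theta=n^{-1/2}$. For each $w\in\{R,R/8,\dots,R/8^{n-1}\}$, divide $[0,R]$ into intervals $I$ of length $w$. To each $I$ we attach the tent function $t_I(s)=\theta\operatorname{dist}(s,\mathbb R\setminus I)$. For a sum $g$ of distinct tents, let
\[
A(g)=\{x\in\Z^2:0\le x_1\le R,\ g(x_1)<x_2\le R\}.
\]
We have $0\le g\le\theta R$ and $|g'|\le\sqrt n$. The derivatives of distinct tents are orthogonal in $L^2$, so $\int(g')^2\le n\theta^2R=R$ and $\int|g'|\le R$. Consequently, with an absolute constant $C$,
\begin{equation}\label{eq:per}
|\partial A(g)|\le CR,\qquad P(A(g))\le CRS(R).
\end{equation}

We start from $g=0$ and the field $h$, and we examine the intervals one at a time, in order of decreasing length. When $I$ is examined, its \emph{core} is defined from the current $g$ by
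\[
K=\{x\in\Z^2:x_1\text{ is in the middle half of }I,\ \ \theta w/10<x_2-g(x_1)\le\theta w/5\}.
\]
Let $\xi$ be the sum of the current field over $K$, divided by $|K|^{1/2}$.
\begin{itemize}
\item If $\xi\ge0$, we \emph{reject} $I$ and change nothing.
\item If $\xi<0$, we replace $g$ by $g+t_I$. We also add $(\xi'-\xi)|K|^{-1/2}\one_K$ to the field, where $\xi'$ is a new independent standard Gaussian.
\end{itemize}

Since $w\ge8^n$, the following three facts hold for large $n$.
\begin{enumerate}
\item We have $|K|\ge\theta w^2/49$.
\item The set $K+\Lambda_{k'}$ is contained in $\Lambda\setminus A(g+t_I)$. Indeed, $t_I\ge\theta w/4$ on the middle half of $I$, and the margin $\theta w/20$ exceeds $k'(1+\sqrt n)$.
\item A rejected core lies in $A(\tilde g)$ for every function $\tilde g$ that can be obtained by adding later tents. Indeed, these tents add at most $\theta w/14$ on $I$.
\end{enumerate}
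By facts 2 and 3, $K+\Lambda_{k'}$ is disjoint from all previously rejected cores. By induction, given the decisions made so far, the current field is a standard Gaussian field conditioned to have a nonnegative sum on each rejected core. Equivalently, it has the law of
\begin{equation}\label{eq:law}
\tilde h+\sum_{K'\text{ rejected}}\frac{|\tilde h(K')|-\tilde h(K')}{|K'|}\,\one_{K'},
\end{equation}
where $\tilde h$ is a standard Gaussian field. Let $A^*$ and $h^*$ be the final region and the final field.

\begin{proposition}\label{prop:lower}
For large $n$, we have $\E X(A^*,h^*)\ge\eps mRn^{3/4}/28$.
\end{proposition}

\begin{proof}
Let $\phi$ be the standard Gaussian density and put $\chi(t)=(2\phi(t))^{-1}\int_{|t|}^\infty\phi$. For a standard Gaussian $\xi$, we have $\operatorname{Cov}(\one_{\{\xi\ge0\}},\one_{\{\xi>t\}})=\chi(t)\phi(t)$. Hence, for Lipschitz $\psi$ and an independent copy $\xi'$ of $\xi$,
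\begin{equation}\label{eq:cov}
\E\big[\one_{\{\xi<0\}}(\psi(\xi')-\psi(\xi))\big]=\operatorname{Cov}\big(\one_{\{\xi\ge0\}},\psi(\xi)\big)=\E[\chi(\xi)\psi'(\xi)].
\end{equation}
Note that $0<\chi\le1$ and $\E\chi(\xi)=(2\pi)^{-1/2}>0.39$.

Consider the step at which $I$ is examined, and condition on the previous decisions. Write $A=A(g)$ and $A'=A(g+t_I)$. Let $\hat h$ be the current field and $\hat h'$ the field with $\xi$ replaced by $\xi'$. The increment of $X$ at this step is
\[
\one_{\{\xi<0\}}\big(X(A',\hat h')-X(A',\hat h)\big)+\one_{\{\xi<0\}}Y(\hat h),\qquad Y=X(A',\cdot)-X(A,\cdot).
\]

On $K+\Lambda_{k'}$, the field $\hat h$ is standard Gaussian and independent of its other coordinates. By \eqref{eq:cov} and \eqref{eq:D2}, the first term therefore has expectation at least
\[
\eps|K|^{1/2}\,\E\Big[\chi(\xi)\frac1{|K|}\sum_{x\in K}D^{\rm loc}_x\Big]\ge\eps|K|^{1/2}\big(0.39\,m-C_{k'}|K|^{-1/2}\big).
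\]
Here we used Lemma \ref{lem:loc}, together with the fact that the average of $D^{\rm loc}$ over $K$ has variance $O(1/|K|)$.

The function $Y$ is nondecreasing in every coordinate, and the shift in \eqref{eq:law} is nonnegative and vanishes on $K$. So replacing $\hat h$ by $\tilde h$ can only decrease the expectation of the second term. Since $Y$ is odd, $\E Y(\tilde h)=0$. By \eqref{eq:cov} and \eqref{eq:D1},
\[
\E\big[\one_{\{\xi<0\}}Y(\tilde h)\big]=-\eps|K|^{-1/2}\,\E\Big[\chi(\xi)\sum_{x\in K}(D^{A'}_x-D^A_x)\Big]\ge-0.1\,\eps m|K|^{1/2}.
\]

For large $n$, the expected increment is thus at least $\eps m|K|^{1/2}/4\ge\eps mw\sqrt\theta/28$. The initial value of $X$ has mean zero, and the lengths $w$ of all the intervals add up to $nR$. Since $n\sqrt\theta=n^{3/4}$, the proposition follows.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For large $n$, we have $\E X(A^*,h^*)\le Cm^2RS(R)+C'R$, where $C$ is absolute and $C'$ does not depend on $n$.
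\end{proposition}

\begin{proof}
Condition on all the decisions, write $A=A^*$, and represent $h^*$ as in \eqref{eq:law}. Then $h^*=\tilde h$ outside $A$. There are at most $8^n$ cores, each with at least $8^n$ sites. So the event $\mathcal G=\{\eps\|h^*-\tilde h\|_\infty\le\eta\}$ has probability $1-o(1)$ as $n\to\infty$, uniformly in the decisions.

For $s\in[0,1]$, multiply all couplings between $A$ and $\Z^2\setminus A$ by $s$. Let $X_s$ be the resulting value of $X(A,h^*)$, and let $\mu_s^\pm$ be the two Gibbs measures. At $s=0$ the contributions of $A$ to the two free energies cancel. Hence $X_0$ is an odd function of the field outside $A$, and $\E X_0=0$. It follows that
\begin{equation}\label{eq:interp}
\E X(A,h^*)=\int_0^1\sum_zJ(z)\,\E\sum_{x\in A,\ x+z\notin A}\big(\mu_s^+(\sigma_x\sigma_{x+z})-\mu_s^-(\sigma_x\sigma_{x+z})\big)\,ds .
\end{equation}
Let $z_0$ be a large constant, independent of $n$. The terms with $|z|<z_0$ contribute $O(R)$ by \eqref{eq:per}. Those with $|z|>L$ contribute $O(1)$.

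Fix $z$ with $z_0\le|z|\le L$, and tile $\Z^2$ by squares $Q$ of side $N$. Call $Q$ \emph{clean} if $Q\subset A$ and $Q+z\subset\Lambda\setminus A$. If a square that is not clean contributes to the inner sum in \eqref{eq:interp}, then $Q$ or $Q+z$ contains an edge of $\partial A$. There are at most $2|\partial A|$ such squares. After summing over $z$, they contribute $O(R)$ in total.

Let $Q$ be clean, and condition $\mu_s^\pm$ on the spins outside $Q\cup(Q+z)$. The total coupling between $Q$ and $Q+z$ tends to zero as $|z|\to\infty$. So, for large $z_0$, deleting it changes the conditional mean of $\sum_{x\in Q}\sigma_x\sigma_{x+z}$ by at most $m^2N^2/2$. After this deletion the two squares are independent. On $\mathcal G$, their magnetization profiles belong to $\cM_Q(\tilde h)$ and $\cM_{Q+z}(\tilde h)$. Since the squares are disjoint, Lemma \ref{lem:two} applies, and for large $n$ we obtain
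\[
\E\Big|\sum_{x\in Q}\mu_s^\pm(\sigma_x\sigma_{x+z})\Big|\le\Big(2m^2+\frac{m^2}2+\P(\mathcal G^c)\Big)N^2\le3m^2N^2 .
\]
There are at most $d_A(z)/(2N^2)$ clean squares. Their total contribution to \eqref{eq:interp} is therefore at most $6m^2P(A)$, and \eqref{eq:per} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that $m>0$, and let $\kappa'>\kappa$. Since $S$ is nondecreasing, there are infinitely many $n$ with $S(64^n)\le C\kappa'n^{3/4}$, where $C$ is absolute. For these $n$, Propositions \ref{prop:lower} and \ref{prop:upper} give
\[
\frac{\eps m}{28}\le Cm^2\kappa'+C'n^{-3/4}.
\]
Letting $n\to\infty$ and then $\kappa'\downarrow\kappa$, we obtain $\kappa m\ge c_2\eps$. When $\kappa=0$ this is impossible, so that $m=0$; this proves Theorem \ref{thm:main}(ii) as well.
\end{proof}

\end{document}
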